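\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vb}{\mathrm{vb}}
\newcommand{\conv}{\mathrm{conv}\,}
\newcommand{\sgn}{\mathrm{sgn}}

\title{Hardness of Approximating Vector Balancing Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vector balancing constant of a finite family $U\subset\R^d$, also called its hereditary discrepancy, is the least $r$ such that every subfamily of $U$ has a signed sum of norm at most $r$. We prove that it is NP-hard to approximate within a factor of
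\[
(\ln d)^{1-o(1)}
\]
in the maximum norm, where the known hardness factor was $2$, and within
\[
(\ln d)^{1/2-o(1)}
\]
in the Euclidean norm, where the exponent is optimal. For set systems, we show that every constant factor is NP-hard, and that $(\ln d)^{1-\delta}$ is hard under quasi-polynomial reductions. The proofs use the PCP theorem, expander walks and partial colorings.
\end{abstract}

\maketitle

\section{History and results}\label{intro}

Most theorems on vector balancing describe the worst family of vectors in a given class. This article is about the balancing constant of a single family. For $U=(u_1,\dots,u_n)$ in $\R^d$ and an origin-symmetric convex body $L\subset\R^d$, let
\[
\vb(U,L)=\max_{I\subseteq[n]}\ \min_{x\in\{\pm1\}^I}\Big\|\sum_{i\in I}x(i)u_i\Big\|_L ,
\]
where $[n]=\{1,\dots,n\}$. We write $B_p^d$ for the unit ball of $\ell_p^d$.

\begin{question}[Vector balancing for a given family]\label{question}
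Let $p=2$ or $p=\infty$. Given a family $U$ of rational vectors, within what factor can $\vb(U,B_p^d)$ be determined in polynomial time?
\end{question}

\noindent
The number $\vb(U,B_\infty^d)$ is the \emph{hereditary discrepancy} of the matrix with columns $u_i$, introduced by Lov\'asz, Spencer and Vesztergombi~\cite{LSV86}. For vectors with $0/1$ coordinates, it is the hereditary discrepancy of a system of $d$ sets on $n$ points. Its importance comes from rounding. By the argument of~\cite{LSV86}, which works in every norm, for each $I\subseteq[n]$ and $x_0\in[-1,1]^I$ there is $x\in\{\pm1\}^I$ with
\begin{equation}\label{LSV}
\Big\|\sum_{i\in I}\big(x(i)-x_0(i)\big)u_i\Big\|_L\le 2\,\vb(U,L).
\end{equation}

The worst case is by now well understood. For $U\subset B_p^d$ the constant is at most $\sqrt d$ when $p=2$, and $O(\sqrt d)$ when $p=\infty$ by Spencer's theorem~\cite{Sp85}. Ambrus and Bozzai~\cite{AB24} obtained the same bounds in the colorful setting, in which one vector is selected from each of several families. Recently, Guo, Fang and Lu~\cite{GFL26} proved the Koml\'os conjecture, Akbas and Sra~\cite{AS26} the matrix Spencer conjecture, and Reis~\cite{Re26} the optimal bound for zonotopes. One would like to have a single efficiently computable estimate which gives the right order of magnitude for every family. Question~\ref{question} asks how close one can come to that.

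Nikolov, Talwar and Zhang~\cite{NTZ13} showed that a polylogarithmic factor is achievable. The best known factor for the maximum norm comes from the $\gamma_2$ factorization norm.

\begin{theorem}[Matou\v{s}ek, Nikolov, Talwar~\cite{MNT20}]\label{thm_MNT}
$\vb(U,B_\infty^d)$ can be approximated in polynomial time within a factor of $O((\ln d)^{3/2})$.
\end{theorem}

Dadush, Nikolov, Talwar and Tomczak-Jaegermann~\cite{DNTT18} gave a polylogarithmic approximation for all norms. To our knowledge, the strongest result in the opposite direction has been the following.

\begin{theorem}[Austrin, Guruswami, H{\aa}stad~\cite{AGH17}]\label{thm_AGH}
It is NP-hard to approximate $\vb(U,B_\infty^d)$ within any constant factor smaller than $2$.
\end{theorem}

This left open whether a constant factor approximation exists. We show that, unless $\mathrm P=\mathrm{NP}$, a power of the logarithm must be lost in both norms. Throughout, $c$ and $C$ denote positive absolute constants.

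\begin{theorem}[Hardness in Maximum Norm]\label{InfinityThm}
It is NP-hard to approximate $\vb(U,B_\infty^d)$ within a factor of
\[
\frac{c\ln d}{(\ln\ln d)^4}.
\]
\end{theorem}

For the Euclidean norm, we answer Question~\ref{question} up to a power of $\ln\ln d$.

\begin{theorem}[Threshold in Euclidean Norm]\label{EuclideanThm}
It is NP-hard to approximate $\vb(U,B_2^d)$ within a factor of
\[
\frac{c\sqrt{\ln d}}{(\ln\ln d)^{5/2}},
\]
whereas it can be approximated in polynomial time within a factor of $C\sqrt{\ln 2d}$.
\end{theorem}

The algorithm in Theorem~\ref{EuclideanThm} is a short combination of known ideas, and we include it to show that the exponent is sharp. The vectors in the two hardness proofs have coordinates of very different sizes. The classical case of set systems requires a separate construction.

\begin{theorem}[Hardness for Set Systems]\label{SetThm}
It is NP-hard to approximate the hereditary discrepancy of a set system within any constant factor. Moreover, for every $\delta>0$, no polynomial time algorithm approximates the hereditary discrepancy of a system of $d$ sets within a factor of $(\ln d)^{1-\delta}$, unless every problem in NP can be solved in deterministic quasi-polynomial time.
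\end{theorem}

These results also concern colorful balancing. Given families $V_1,\dots,V_n$, consider the largest distance from a point of $\sum_{i\in I}\conv V_i$ to the set $\sum_{i\in I}V_i$, over all $I\subseteq[n]$. This is the vertex approximation error estimated in~\cite{AB24}. For $V_i=\{\pm u_i\}$, it lies between $\vb(U,L)$ and $2\,\vb(U,L)$ by~\eqref{LSV}. Hence it is as hard to approximate as $\vb(U,L)$.

The idea of the proofs is as follows. We arrange the vectors in $h$ levels of growing size. A level forces an error of order $1$ if a sizeable part of it is selected, and almost no error otherwise. Each vector also has a tiny component in the coordinates of the earlier levels, which encodes a few literals of a Boolean formula. If the formula is satisfiable, one can select vectors whose tiny components are useless for balancing, and the errors of all levels add up. If the formula is far from satisfiable, any sizeable selection contains contradictory literals. Then the tiny components can be combined to cancel the errors of the earlier levels, and only one level counts.

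Several ingredients have predecessors. Errors that add up over many levels appear in the tree and Haar matrices of Kunisky~\cite{Ku23} and of Li and Nikolov~\cite{LN24}. Indexing objects by queries and their answers goes back to Feige et al.~\cite{FGLSS96}, and its combination with expander walks to Alon et al.~\cite{AFWZ95}. Hadamard matrices were used by Charikar, Newman and Nikolov~\cite{CNN11} in their hardness proof for ordinary discrepancy. For further background, see the monograph of Bansal and Nikolov~\cite{BN26}.

Two questions remain open. For the maximum norm, we do not determine the optimal exponent, which Theorems~\ref{thm_MNT} and~\ref{InfinityThm} place between $1$ and $3/2$. Also, our proofs do not cover the variant in which the vectors may be taken from the whole convex hull of $\pm U$.

\section{Reducing to Many Channels}\label{Channels}

By a \emph{formula} we mean a conjunction of clauses, each consisting of literals of three distinct variables, in which every variable occurs in exactly five clauses. A formula with $N$ variables has $M=5N/3$ clauses. We use the PCP theorem in the following form.

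\begin{theorem}[Feige~\cite{Fe98}]\label{PCP}
There is a constant $\gamma\in(0,1)$ for which it is NP-hard to distinguish satisfiable formulas from formulas in which every assignment violates at least $\gamma M$ clauses.
\end{theorem}

Formulas of the second kind will be called \emph{far}. Both kinds are preserved by taking disjoint copies, so we always assume that $N$ is large.

The next statement contains the common part of Theorems~\ref{InfinityThm} and~\ref{EuclideanThm}. We write a vector of $\R^{n_1}\times\dots\times\R^{n_h}$ as $z=(z_1,\dots,z_h)$, and we call the $h$ factors \emph{channels}.

\begin{prop}[Channel gap]\label{gap}
Let $\varphi$ be a formula with $N$ variables, and let $h=\lfloor\ln N/(\ln\ln N)^3\rfloor$. In polynomial time, one can construct powers of four $n_1\le\dots\le n_h$ and a family $U$ of rational vectors in $\R^{n_1}\times\dots\times\R^{n_h}$ with the following properties.
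\begin{itemize}
\item[(i)] If $\varphi$ is satisfiable, then $U$ has a subfamily all of whose signed sums $z$ satisfy
\[
\|z_j\|_2\ge b\sqrt{n_j}\quad\text{for every }j\in[h],\qquad\text{where } b=\frac{c}{\ln h}.
\]
\item[(ii)] If $\varphi$ is far, then every subfamily of $U$ has a signed sum $z$ with $\sum_{j}\|z_j\|_\infty\le C$.
\end{itemize}
\end{prop}

We prove Proposition~\ref{gap} in Section~\ref{GapProof}, after deriving the two theorems from it. We will also need the following standard facts about walks on expanders.

\begin{lemma}\label{walks}
For every $\beta\in(0,1)$ there is an integer $\Delta\le(2/\beta)^C$ with the following property. For all $n$ and $D$, one can construct in time polynomial in $n\Delta^D$ a list $W(n,D,\beta)$ of $n\Delta^{D-1}$ elements of $[n]^D$ such that
\begin{itemize}
\item[(i)] every element of $[n]$ occurs exactly $\Delta^{D-1}$ times at each position;
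\item[(ii)] if $A\subseteq[n]$ and $|A|\ge\beta n$, then the proportion of tuples with no entry in $A$ is at most $(1-\beta/2)^{D-1}$;
\item[(iii)] if $A_1,\dots,A_D\subseteq[n]$ have at least $\beta n$ elements each, then some tuple lies in $A_1\times\dots\times A_D$.
\end{itemize}
\end{lemma}

\begin{proof}
Explicit expanders of constant degree exist on any number of vertices \cite[Chapter~21]{ArBa09}. A suitable power of one is a $\Delta$-regular multigraph on $[n]$ whose nontrivial eigenvalues are at most $\beta\Delta/2$ in absolute value. We list all its walks with $D$ vertices. Then (i) is clear, and (ii) is \cite[Theorem~3.6]{HLW06}.

By the expander mixing lemma \cite[Lemma~2.5]{HLW06}, two sets with no edge between them have sizes whose product is at most $(\beta n/2)^2$. So if at least $\beta n/2$ vertices are endpoints of walks in $A_1\times\dots\times A_i$, then at least $\beta n/2$ vertices of $A_{i+1}$ are adjacent to one of them. This proves (iii) by induction.
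\end{proof}

\section{The Case of the Euclidean Norm}\label{EuclideanProof}

Let $V_k$ be the largest $k$-dimensional volume of a parallelotope spanned by $k$ members of $U$, and put
\[
v(U)=\max_k\sqrt k\,V_k^{1/k}.
\]
The first inequality below is the volume bound of~\cite{LSV86} and Banaszczyk~\cite{Ba93}. The proof of the second uses the step direction of the Gram--Schmidt walk~\cite{BDGL19}.

\begin{prop}[Volume estimate in Euclidean norm]\label{volume}
For every finite family $U$ in $\R^d$,
\[
\tfrac19\,v(U)\le\vb(U,B_2^d)\le2\sqrt{1+\ln d}\;v(U).
\]
\end{prop}

\begin{proof}
Take $k$ vectors attaining $V_k$. By~\eqref{LSV}, the parallelotope $\sum[-u_i,u_i]$, of volume $2^kV_k$, is covered by $2^k$ balls of radius $2\,\vb(U,B_2^d)$. The volume of $B_2^k$ is at most $(2\pi e/k)^{k/2}$, and $2\sqrt{2\pi e}<9$. This gives the first inequality.

For the second, fix a subfamily and regard it as a matrix $A$. We move a point $x$ from the origin to a vertex of the cube. Suppose that $k\ge1$ coordinates of $x$ lie in $(-1,1)$. Order the corresponding vectors greedily, always taking next the one farthest from the span of its predecessors. These distances are non-increasing, and their product is at most $V_k$, so the last one is at most $V_k^{1/k}$. Hence there is a vector $w$, supported on these $k$ coordinates and equal to $1$ at one of them, with $\|Aw\|_2\le V_k^{1/k}$.

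Change the sign of $w$ if necessary, so that $\langle Ax,Aw\rangle\le0$, and move $x$ in the direction $w$ until a new coordinate reaches $\pm1$. The multiple of $w$ that we add is at most $2$. Thus $\|Ax\|_2^2$ grows by at most $4V_k^{2/k}$, which is at most $4v(U)^2/k$ and vanishes for $k>d$. Each value of $k$ occurs at most once, and summing over $k$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{EuclideanThm}]
Nikolov~\cite{Ni15} gave a deterministic polynomial time algorithm which approximates the largest $k\times k$ principal minor of a positive semidefinite matrix within a factor of $C^k$. Applied to the Gram matrix of $U$ for each $k$, it approximates $v(U)$ within a constant factor. By Proposition~\ref{volume}, this proves the second assertion.

For the first, take the family of Proposition~\ref{gap} and divide the coordinates of channel $j$ by $\sqrt{n_j}$. The Euclidean balancing constant of the new family is at least $b\sqrt h$ if $\varphi$ is satisfiable, and at most $C$ if $\varphi$ is far. Since $N\le d\le N^{O(1)}$ (we may add zero coordinates), we have $b\sqrt h\ge c\sqrt{\ln d}/(\ln\ln d)^{5/2}$. The claim follows from Theorem~\ref{PCP}.
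\end{proof}

\section{The Case of the Maximum Norm}\label{InfinityProof}

The norm $\sum_j\|z_j\|_\infty$ is a maximum of linear functionals, but there are too many of them for a polynomial time reduction. We keep only those that correspond to walks.

\begin{proof}[Proof of Theorem~\ref{InfinityThm}]
Take the family of Proposition~\ref{gap}, and let $n=n_h$ and $\beta=1/(2h^2)$. Each $n_j$ divides $n$, so we may extend $z_j$ periodically to $[n]$. Apply to the family the linear map whose coordinates are
\[
z\mapsto\sum_{j=1}^h\sigma_j\,z_j(i_j),\qquad (i_1,\dots,i_h)\in W(n,h,\beta),\quad\sigma\in\{\pm1\}^h.
\]
The number of coordinates is $d\le n\,h^{O(h)}=N^{O(1)}$. If $\varphi$ is far, the new family has balancing constant at most $C$ in the maximum norm.

Suppose that $\varphi$ is satisfiable, and let $z$ be a signed sum of the subfamily in Proposition~\ref{gap}(i). If $|z_j(i)|\ge bh$ for some $i$ and $j$, then by Lemma~\ref{walks}(i) some coordinate of the image of $z$ is at least $bh$. Otherwise, let $A_j=\{i\in[n]:|z_j(i)|\ge b/2\}$. Then
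\[
b^2\le\frac1n\sum_{i\in[n]}z_j(i)^2\le\frac{b^2}4+\frac{|A_j|}{n}\,b^2h^2,
\]
so $|A_j|\ge\beta n$ for every $j$. By Lemma~\ref{walks}(iii), some coordinate of the image is at least $bh/2$. Hence the balancing constant is at least $bh/2\ge c\ln d/(\ln\ln d)^4$, and Theorem~\ref{PCP} applies.
\end{proof}

\section{Useful Properties of Far Formulas}\label{Far}

Both of our constructions index their vectors in the same way. Given $\eps\in(0,1/2]$, let $D$ be the least integer with
\begin{equation}\label{Deta}
(1-\gamma/12)^{D-1}<\eps/8,\qquad\text{and put}\qquad\eta=3^{-D}\eps/8 .
\end{equation}
Thus $D=O(\ln(1/\eps))$ and $1/\eta=\eps^{-O(1)}$. Repeated members of a list are regarded as distinct.

\begin{definition}\label{system}
A \emph{column system} over a formula with $M$ clauses consists of
\begin{itemize}
\item[(i)] a list $Q$ of $D$-tuples of clauses, called \emph{queries}, such that any $\eps|Q|/4$ or more queries together contain all but at most $\gamma M/6$ clauses;
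\item[(ii)] a finite list $Y$ of \emph{letters};
\item[(iii)] a finite set $G$ of \emph{sites}, each having a \emph{type} $(\kappa,y_1,\dots,y_D)\in Q\times Y^D$, such that no type is used more than $2J$ times, where $J=|G|/(|Q||Y|^D)$.
\end{itemize}
An \emph{answer} to a query is a tuple $\alpha=(\alpha_1,\dots,\alpha_D)$, where $\alpha_i$ is a literal of the $i$th clause. A \emph{column} is a pair formed by a site and one of the $3^D$ answers to its query. A set of columns is \emph{dense} if it occupies more than $\eps|G|$ sites.
\end{definition}

Let $S$ be a set of columns. The \emph{label} of a column consists of its type and its answer. A label is \emph{rich} if at least $\eta J$ columns of $S$ carry it.

\begin{definition}\label{available}
A literal $\ell$ is \emph{available} if there are a query $\kappa$, an answer $\alpha$, a position $i$ with $\alpha_i=\ell$, letters $y_j$ for $j\ne i$, and a sublist $Y_\ell$ of at least $\eta|Y|$ letters, such that $(\kappa,y_1,\dots,y_D,\alpha)$ is rich for every $y_i\in Y_\ell$. A variable is \emph{conflicted} if both of its literals are available.
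\end{definition}

For every available literal we fix such data. For $y\in Y_\ell$, let $\pi_{\ell,y}\in\R^S$ be the uniform probability vector on the columns of $S$ which carry the above label with $y_i=y$. Then
\begin{equation}\label{pi}
\|\pi_{\ell,y}\|_1=1\qquad\text{and}\qquad\|\pi_{\ell,y}\|_\infty\le\frac1{\eta J}.
\end{equation}
These vectors allow us to vary the letter attached to $\ell$ while keeping the rest of the label fixed.

\begin{lemma}[Conflicts]\label{conflict}
If the formula is far and has $N$ variables, and $S$ is dense, then at least $\gamma N/6$ variables are conflicted.
\end{lemma}

\begin{proof}
Call a pair $(\kappa,\alpha)$ \emph{popular} if it extends to a rich label in at least $\eta|Y|^D$ ways. At most $3^D\eta|G|=\eps|G|/8$ columns of $S$ have a label which is not rich. At most $2\cdot3^D\eta|G|=\eps|G|/4$ columns have a rich label which belongs to an unpopular pair. So at least $\eps|G|/2$ sites have a query with a popular answer. A query is used by at most $2|G|/|Q|$ sites, hence there are at least $\eps|Q|/4$ such queries.

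By averaging over the letters at the other positions, every literal of a popular answer is available. By Definition~\ref{system}(i), all but at most $\gamma M/6$ clauses therefore contain an available literal.

Let $X$ be the set of conflicted variables. Choose an assignment which satisfies all available literals of the variables outside $X$. It violates at most $\gamma M/6+5|X|$ clauses. As the formula is far, $|X|\ge\gamma M/6\ge\gamma N/6$.
\end{proof}

\section{Proof of the Channel Gap Proposition}\label{GapProof}

We need two more tools. The first is a list of letters of which every sizeable part has a well-conditioned affine span. Its proof is a quantitative form of the Schwartz--Zippel argument.

\begin{lemma}\label{alphabet}
Let $T\ge1$, $r=\lceil\log_2(T+1)\rceil$, $P=\lceil2r/\eta\rceil$ and $\Lambda=(4P)^r$. There is an explicit list $Y$ of $P^r$ integer vectors in $[0,\Lambda]^T$ with the following property. For every sublist $Y'$ with $|Y'|\ge\eta|Y|$ and every $t\in[T]$, there are real numbers $(\mu_y)_{y\in Y'}$ with
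\[
\sum\mu_y=0,\qquad\sum\mu_y\,y=e_t,\qquad\sum|\mu_y|\le\Lambda.
\]
\end{lemma}

\begin{proof}
Fix distinct nonempty sets $I_1,\dots,I_T\subseteq[r]$. For each $\tau\in[P]^r$, put into $Y$ the vector with coordinates $\prod_{i\in I_t}\tau_i$, $t\in[T]$.

We claim that if a multilinear polynomial in $r$ variables has a coefficient of absolute value at least $1$, then its absolute value is at least $(4P)^{-r}$ on all but a proportion $r/P$ of $[P]^r$. For $r=1$, if $|a\tau+a'|<1/(4P)$ at two points of $[P]$, then $|a|<1/(2P)$ and $|a'|<1$, which is impossible. For $r>1$, write the polynomial as $f\tau_r+f'$, apply the induction hypothesis to whichever of $f,f'$ contains the large coefficient, and then use the case $r=1$.

Since $r/P<\eta$, it follows that $\max_{y\in Y'}|\langle w,(1,y)\rangle|\ge\|w\|_\infty/\Lambda$ for every $w\in\R^{1+T}$. By separation, the convex hull of the vectors $\pm(1,y)$, $y\in Y'$, contains $\Lambda^{-1}B_1^{1+T}$. In particular, it contains $\Lambda^{-1}(0,e_t)$.
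\end{proof}

The second tool is a simultaneous version of Spencer's theorem. We derive it from the partial coloring lemma, whose exact form below follows from the published one by compactness. Write $\ln_+t=\max\{\ln t,0\}$.

\begin{lemma}[Lovett, Meka~\cite{LM15}]\label{LM}
Let $x_0\in[-1,1]^m$. Let finitely many vectors $v_i\in\R^m$ and thresholds $\lambda_i\ge0$ be given, with $\sum_ie^{-\lambda_i^2/16}\le m/16$. Then there is $x\in[-1,1]^m$ with at least $m/2$ coordinates equal to $\pm1$, such that $|\langle v_i,x-x_0\rangle|\le\lambda_i\|v_i\|_2$ for all $i$.
\end{lemma}

Call a matrix \emph{$\delta$-small} if its largest entry in absolute value, multiplied by the square root of its rank, is at most $\delta$.

\begin{lemma}[Simultaneous Rounding]\label{rounding}
Let $A_0,A_1,\dots,A_r$ be matrices with $n$ columns, $r\ge1$. Suppose that $A_0$ has $d_0$ rows and entries of absolute value at most $d_0^{-1/2}$, and that $A_1,\dots,A_r$ are $\delta$-small and have at most $d$ rows. Then for every $x_0\in[-1,1]^n$ there is $x\in\{\pm1\}^n$ with
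\[
\|A_0(x-x_0)\|_\infty\le C\qquad\text{and}\qquad\|A_i(x-x_0)\|_\infty\le C\delta\sqrt{r\ln(2rd)}\quad\text{for }i\in[r].
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{LM} repeatedly to the coordinates which are not yet $\pm1$. Suppose there are $m$ of them. Give the rows of $A_0$ the threshold $4\sqrt{\ln_+(32d_0/m)}$. They contribute at most $m/32$ to the sum in Lemma~\ref{LM}. Let $\rho_i$ be the rank of $A_i$. If $\rho_i\le m/(32r)$, give the threshold $0$ to a basis of the row space of $A_i$. Otherwise, give all rows of $A_i$ the threshold $4\sqrt{\ln(32rd)}$. In both cases $A_i$ contributes at most $m/(32r)$, so the lemma applies.

In this round, $A_0x$ changes by at most $4\sqrt{(m/d_0)\ln_+(32d_0/m)}$ in the maximum norm. The vector $A_ix$ changes only if $m<32r\rho_i$, and then by at most $4\delta\sqrt{(m/\rho_i)\ln(32rd)}$. Since $m$ at least halves in each round, the sums of these bounds are as claimed.
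\end{proof}

\begin{proof}[Proof of Proposition~\ref{gap}]
\emph{Parameters.} Let $\delta=h^{-3}$ and $\eps=\delta^2$, and define $D,\eta$ by~\eqref{Deta}. Let $\Delta$ be the constant given by Lemma~\ref{walks} for $\beta=\gamma/6$. Put $T=hD\Delta^{D-1}$, and take $Y$ and $\Lambda$ from Lemma~\ref{alphabet}. Let $\omega=\delta/(2DT\Lambda)$, and let $J$ be the least multiple of $3$ with
\begin{equation}\label{J}
J\ge\frac{2\Lambda^2}{\omega^2\delta^2}\qquad\text{and}\qquad J\ge\frac{3^DDT\Lambda}{\omega\eta}.
\end{equation}
Finally, let $\Gamma=\frac53|Y|^DJ$. Then $D=O(\ln h)$ and $T=h^{O(1)}$, while $|Y|$, $\Lambda$ and $J$ are $\exp(O(\ln^2h))$. So $\ln\Gamma=O(\ln^3h)$, and $\Gamma^{h+1}=N^{O(1)}$ by the choice of $h$. It follows that everything below can be constructed in polynomial time.

\medskip
\emph{Construction.} Let $\varphi_k$ consist of $\Gamma^k$ disjoint copies of $\varphi$, indexed by the residues modulo $\Gamma^k$. For $k\in[h]$, \emph{level $k$} is the column system over $\varphi_k$ with the queries $W(M\Gamma^k,D,\gamma/6)$, the letters $Y$, and exactly $J$ sites of each type. Definition~\ref{system}(i) holds by Lemma~\ref{walks}(ii) and~\eqref{Deta}. The set $G_k$ of its sites has size
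\[
|G_k|=M\Gamma^k\Delta^{D-1}|Y|^DJ=N\Gamma^{k+1}\Delta^{D-1}.
\]
Hence we can fix a bijection between $G_k$ and $W(N\Gamma^{k+1},D,\gamma/6)$. In this way each site $g\in G_k$ receives $D$ \emph{slots} $(g,1),\dots,(g,D)$, each holding a variable of $\varphi_{k+1}$.

For $j<k$, reducing the index of the copy modulo $\Gamma^{j+1}$ maps the variables of $\varphi_k$ onto those of $\varphi_{j+1}$, with fibers of equal size. A variable of $\varphi_k$ is \emph{linked} to the slots of level $j$ which hold its image. By Lemma~\ref{walks}(i), it is linked to at most $T$ slots over all $j<k$. We number these slots by $t=1,2,\dots$

Channel $j$ has the basis vectors $e_{g,p}$, where $g\in G_j$ and $0\le p\le D$. We add unused coordinates to raise its dimension to the next power of four, $n_j<4(D+1)|G_j|$. Let $\sgn(\ell)$ be $1$ for a positive and $-1$ for a negated literal. If $(g,p)$ is the $t$th slot linked to the variable of $\ell$, put
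\[
f_t(\ell)=e_{g,p}-\sgn(\ell)\,e_{g,0},
\]
and put $f_t(\ell)=0$ if there is no such slot. To a column $a$ with site $g(a)$, letters $y_1,\dots,y_D$ and answer $\alpha$, we assign the vector
\[
u_a=e_{g(a),0}+s_a,\qquad\text{where}\qquad s_a=\omega\sum_{i\in[D]}\sum_{t\in[T]}y_i(t)\,f_t(\alpha_i).
\]
By the choice of $\omega$, we have $\|s_a\|_1\le\delta$.

Let $H$ be the orthogonal map which acts on channel $j$ as a Hadamard matrix divided by $\sqrt{n_j}$. The family $U$ consists of the vectors $Hu_a$, for all columns of all levels. Note that
\begin{equation}\label{flat}
\|(Hz)_j\|_\infty\le\|z\|_1/\sqrt{n_j}\qquad\text{for every }z.
\end{equation}

\medskip
\emph{Proof of (i).} Use the same satisfying assignment in all copies of $\varphi$, with $1$ for true and $-1$ for false. At each site select one column whose answer consists of true literals. Let
\[
w_g=e_{g,0}+\sum_{p\in[D]}\chi(g,p)\,e_{g,p},
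\]
where $\chi(g,p)$ is the value of the variable in the slot $(g,p)$. If $\ell$ is true, then $f_t(\ell)$ is orthogonal to every $w_g$. Therefore each signed sum $z$ of the selected vectors $u_a$ satisfies $\langle w_g,z\rangle=\pm1$ for all $g$. The vectors $w_g$ are orthogonal and have squared length $D+1$, so
\[
\|(Hz)_j\|_2^2=\|z_j\|_2^2\ge\frac{|G_j|}{D+1}\ge\frac{n_j}{4(D+1)^2}.
\]
As $D=O(\ln h)$, this proves (i).

\medskip
\emph{Proof of (ii).} Let $\varphi$ be far. Let $S$ be a set of columns, and let $S_j$ be its part at level $j$. Let $k$ be the largest index for which $S_k$ is dense. If there is none, put $k=0$ and $S_0=\emptyset$.

Call a site of a level $j<k$ \emph{controlled} if one of its slots is linked to a variable of $\varphi_k$ which is conflicted with respect to $S_k$. By Lemma~\ref{conflict}, the images of the conflicted variables make up a proportion at least $\gamma/6$ of the variables of $\varphi_{j+1}$. By Lemma~\ref{walks}(ii), all but $\eps|G_j|$ sites of level $j$ are controlled. Together with the maximality of $k$, this shows that
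\begin{equation}\label{few}
\text{for each $j\ne k$, the set $S_j$ occupies at most $\delta^2n_j$ sites which are not controlled.}
\end{equation}

Let $g$ be controlled, and let $(g,p)$ be the $t$th slot linked to a conflicted variable $v$. For each of the two literals $\ell$ of $v$, apply Lemma~\ref{alphabet} to $Y_\ell$ and $t$, and put $\zeta_\ell=\omega^{-1}\sum_y\mu_y\pi_{\ell,y}\in\R^{S_k}$. Since $\sum\mu_y=0$, the terms of $s_a$ coming from the other $D-1$ positions cancel, and
\[
\sum_{a\in S_k}\zeta_\ell(a)\,s_a=f_t(\ell).
\]
By~\eqref{pi}, the vector $\xi_g=\frac12(\zeta_{\neg v}-\zeta_v)$ therefore satisfies
\begin{equation}\label{xi}
\sum_{a\in S_k}\xi_g(a)\,s_a=e_{g,0},\qquad\|\xi_g\|_1\le\frac\Lambda\omega,\qquad\|\xi_g\|_\infty\le\frac{\Lambda}{\omega\eta J}.
\end{equation}
For all other sites, put $\xi_g=0$. If $\xi_g(a)\ne0$, then the answer of $a$ contains a variable linked to a slot of $g$. Hence each column lies in the support of at most $DT$ of the vectors $\xi_g$.

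We first choose the signs on $S'=S\setminus S_k$. For $a\in S'$, let
\[
u_a'=u_a-\sum_{a'\in S_k}\xi_{g(a)}(a')\,u_{a'}=
\begin{cases}
s_a-\sum_{a'\in S_k}\xi_{g(a)}(a')\,e_{g(a'),0}&\text{if $g(a)$ is controlled,}\\
s_a+e_{g(a),0}&\text{otherwise.}
\end{cases}
\]
The matrix with columns $Hu_a'$, $a\in S'$, is the sum of at most $2h$ matrices, each supported in one channel. All of them are $\delta$-small, as~\eqref{flat} shows:
\begin{itemize}
\item In each channel $j$, the terms $s_a$ give a matrix with entries at most $\delta/\sqrt{n_j}$ and rank at most $n_j$.
\item In each channel $j\ne k$, the terms $e_{g(a),0}$ give a matrix with entries at most $1/\sqrt{n_j}$. Its rank is at most $\delta^2n_j$ by~\eqref{few}.
\item If $k\ge1$, the remaining terms lie in channel $k$. They give a matrix with entries at most $\Lambda/(\omega\sqrt{n_k})$ and rank at most $\sum_{j<k}|G_j|\le2n_k/J$. It is $\delta$-small by~\eqref{J}.
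\end{itemize}
For large $N$ we have $\ln(4hn_h)\le h^2$. Thus Lemma~\ref{rounding}, with $x_0=0$ and $A_0=0$, gives signs $x(a)$, $a\in S'$, for which each of these matrices contributes $O(h^{-3/2})$ in the maximum norm.

Next, let $x_0=-\sum_{a\in S'}x(a)\,\xi_{g(a)}\in\R^{S_k}$. Each site carries $3^D$ columns, so~\eqref{xi} and~\eqref{J} give $\|x_0\|_\infty\le3^DDT\Lambda/(\omega\eta J)\le1$. If $k\ge1$, round $x_0$ to signs $x(a)$, $a\in S_k$, by Lemma~\ref{rounding}. Here $A_0$ has the columns $(He_{g(a),0})_k$, and for $j\in[h]$ the matrix $A_j$ has the columns $(Hs_a)_j$. Then
\[
z:=\sum_{a\in S}x(a)\,Hu_a=\sum_{a\in S'}x(a)\,Hu_a'+\sum_{a\in S_k}\big(x(a)-x_0(a)\big)Hu_a .
\]
On the right, $A_0$ contributes $O(1)$, and at most $3h$ further matrices contribute $O(h^{-3/2})$ each. Every one of them affects a single channel. Hence $\sum_j\|z_j\|_\infty\le C$.
\end{proof}

\section{Reduction to Set Systems}\label{Sets}

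A set system has no tiny entries, so we must produce the two scales differently. The errors will come from the lines of an affine plane, which are small sets, and the corrections from a few much larger sets. For a vector $x$ and a set $A$ of its coordinates, write $x(A)=\sum_{a\in A}x(a)$. A \emph{signing} of a set $S$ is a vector equal to $\pm1$ on $S$ and to $0$ elsewhere.

\begin{prop}[One-sided gap]\label{onesided}
Fix $K\ge1$. Let $\varphi$ be a formula with $N$ variables, where $N$ is large in terms of $K$, and let $2\le h\le(\ln N)^K$ be an integer. In time $\exp(h^{O(1)}\ln N)$, one can construct a number $q$, sets $\mathcal C$ and $R$ of size $N^{O(\ln h)}$, and subsets $F^1_\rho,F^2_\rho\subseteq\mathcal C$ for $\rho\in R$, with the following properties.
\begin{itemize}
\item[(i)] If $\varphi$ is satisfiable, then there is $S\subseteq\mathcal C$ such that for every signing $x$ of $S$, some $\rho$ satisfies $x(F_\rho^1)-x(F_\rho^2)\ge\sqrt{q/2}$.
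\item[(ii)] If $\varphi$ is far, then for every $S\subseteq\mathcal C$ and all $\theta_1,\theta_2\in\{\pm1\}$, there is a signing $x$ of $S$ with
\[
-C\sqrt q/h\le\theta_s\,x(F_\rho^s)\le C\sqrt q\,\ln h\qquad\text{for all }\rho\in R,\ s\in\{1,2\}.
\]
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{SetThm}]
Consider the rooted tree whose nodes are the sequences of at most $h$ elements of $R$. The ground set consists of one copy of $\mathcal C$ for every inner node. For each leaf $(\rho_1,\dots,\rho_h)$ and each $s\in\{1,2\}$, we take the set
\[
\bigcup_{j\in[h]}\{(\rho_1,\dots,\rho_{j-1})\}\times F^s_{\rho_j}.
\]
There are $d=2|R|^h$ sets. A signing of a subset of the ground set consists of signings $x_\nu$ at the inner nodes $\nu$. Put $p_s=0$ at the root, and $p_s(\nu\rho)=p_s(\nu)+x_\nu(F^s_\rho)$. The signed sums of our sets are the values of $p_1$ and $p_2$ at the leaves.

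If $\varphi$ is satisfiable, select the set $S$ from (i) at every inner node. For any signing, we can descend from the root so that $p_1-p_2$ grows by at least $\sqrt{q/2}$ in each step. So the hereditary discrepancy is at least $h\sqrt{q/8}$.

If $\varphi$ is far, we sign a given subset from the root downwards. At the node $\nu$, apply (ii) with signs such that $\theta_sp_s(\nu)\le0$. Then
\[
|p_s(\nu\rho)|\le\max\big\{|p_s(\nu)|+C\sqrt q/h,\ C\sqrt q\ln h\big\},
\]
so the hereditary discrepancy is $O(\sqrt q\ln h)$.

The two cases differ by a factor of at least $ch/\ln h$. For constant $h$ the reduction takes polynomial time, which proves the first assertion. For $h=\lfloor(\ln N)^K\rfloor$ it takes quasi-polynomial time, and $\ln d=O(h\ln h\ln N)\le h^{1+2/K}$. If $K$ is large in terms of $\delta$, then $ch/\ln h>(\ln d)^{1-\delta}$ for large $N$.
\end{proof}

To prove Proposition~\ref{onesided}, we need counterparts of Lemmas~\ref{alphabet} and~\ref{rounding}.

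\begin{lemma}\label{binary}
Let $T=\lceil36/(\eps\eta^2)\rceil$. In time $\exp(T^{O(1)})$, one can find a list $Y$ of $T^{O(1)}$ vectors in $\{0,1\}^{[2]\times[T]}$ with the following property. For every sublist $Y'$ with $|Y'|\ge\eta|Y|$ and all $\theta_1,\theta_2\in\{\pm1\}$, there are real numbers $(\mu_y)_{y\in Y'}$ with $\sum\mu_y=0$ and $\sum|\mu_y|\le32T/\eps$, for which the numbers
\[
z(s,t)=\theta_s\sum_{y\in Y'}\mu_y\,y(s,t)
\]
lie in $[0,1]$ and have sum at least $2T-\eps T/2$. In particular, at most $\eps T$ of them are less than $1/2$.
\end{lemma}

\begin{proof}
Slabs in $\R^{2T}$ have VC-dimension $O(T)$. By the Vapnik--Chervonenkis theorem~\cite{VC71}, there is a list $Y$ of $T^{O(1)}$ points of $\{0,1\}^{2T}$ such that every slab contains the same proportion of $Y$ as of $\{0,1\}^{2T}$, up to an error $\eta/3$. We show that such a list works. Since the required property can be tested by linear programming for each $Y'$, a suitable list can then be found by exhaustive search.

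Multiply the coordinates $(s,t)$ of the letters by $\theta_s$, and let $Z=(16T/\eps)\,\conv(Y'-Y')$. By linear programming duality, the largest coordinate sum of a point of $Z\cap[0,1]^{2T}$ equals
\[
\min_{w\in\R^{2T}}\Big(\max_{z\in Z}\langle w,z\rangle+\sum_i\max\{1-w(i),0\}\Big).
\]
Fix $w$, and suppose that exactly $m$ of its coordinates are at least $\eps/8$. If $m\le\eps T/4$, the second term is at least $(2T-\eps T/4)(1-\eps/8)\ge2T-\eps T/2$.

Otherwise, by the Littlewood--Offord inequality of Erd\H{o}s~\cite{Er45}, the functional $w$ maps a proportion at most $m^{-1/2}\le\eta/3$ of the vertices of the cube into any interval shorter than $\eps/8$. So it cannot map all of $Y'$ into such an interval, and the first term is at least $2T$. Both terms are nonnegative, so the minimum is at least $2T-\eps T/2$.
\end{proof}

In the next lemma, a line $L$ of the affine plane $\F_q^2$ also stands for the set of elements placed on it.

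\begin{lemma}[Rounding in the Plane]\label{plane}
Let $S$ be a set of at most $q^3$ elements, each placed at a point of $\F_q^2$, which occupy $\beta_1q^2$ points in total. Let $\mathcal B$ be a set of $\beta_2q^2$ lines. Let $\mathcal D$ be a family of at most $q^{1/4}$ subsets of $S$, and let $\mathcal E$ be a family of at most $q^3$ subsets of $S$ of size at most $r$. Then for every $x_0\in[-1,1]^S$ there is $x\in\{\pm1\}^S$ for which $e=x-x_0$ satisfies
\begin{itemize}
\item[(i)] $|e(L)|\le C_0\beta_1^{1/3}\sqrt q+O(q^{1/3})$ for every line $L$;
\item[(ii)] $|e(L)|\le C_0\beta_2^{1/3}\sqrt q+O(q^{1/3})$ for $L\in\mathcal B$;
\item[(iii)] $|e(A)|=O(q^{1/3})$ for $A\in\mathcal D$;
\item[(iv)] $|e(A)|=O(\sqrt r\,\ln^2q+q^{1/3})$ for $A\in\mathcal E$.
\end{itemize}
Here $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Every point lies on $q+1$ of the $q^2+q$ lines, and two points lie on exactly one. Hence every real function $f$ on the plane satisfies
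\begin{equation}\label{lines}
\sum_Lf(L)^2=q\sum_gf(g)^2+\Big(\sum_gf(g)\Big)^2.
\end{equation}

We apply Lemma~\ref{LM} repeatedly, as long as the number $m$ of \emph{free} elements, those whose value is not yet $\pm1$, is at least $100q^{1/4}$. In a given round, call a point \emph{heavy} if it carries more than $100$ free elements. Let $m'$ be the number of free elements at the other points, and let $v_L$ be the indicator vector of those among them which lie on $L$. The average of $\|v_L\|_2^2$ over all lines is $m'/q$, and~\eqref{lines} gives $\sum_L(\|v_L\|_2^2-m'/q)^2\le100qm'$. Call $L$ \emph{heavy} if $\|v_L\|_2^2>m'/q+100\sqrt q$. There are at most $m/100$ heavy points and at most $m/100$ heavy lines.

We use six groups of constraints, restricted to the free elements. Four of them have threshold $0$: the indicators of the heavy points, the vectors $v_L$ of the heavy lines, the indicators of the members of $\mathcal D$, and, provided that $|\mathcal B|\le m/100$, the vectors $v_L$ with $L\in\mathcal B$. The fifth consists of all vectors $v_L$, with threshold $4\sqrt{\ln_+(1/\tau)}$, where $\tau=m/(200q^2)$. The sixth consists of the indicators of the members of $\mathcal E$, with threshold $4\sqrt{\ln(100q^3)}$. Each group contributes at most $m/100$ to the sum in Lemma~\ref{LM}, and $6/100<1/16$.

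Since $m'\le\min\{m,100\beta_1q^2\}$, in this round the sum on a line changes by at most
\[
4\sqrt{\ln_+(1/\tau)}\,\Big(15\sqrt{q\min\{\tau,\beta_1\}}+10q^{1/4}\Big).
\]
We have $\sqrt{\min\{\tau,\beta_1\}}\le\beta_1^{1/3}\tau^{1/6}$. There are $O(\ln q)$ rounds, and $\tau$ at least halves in each, so summing gives the bound in (i). A line of $\mathcal B$ is affected only when $\tau<\beta_2$, so the same computation gives the bound in (ii). The sums on the members of $\mathcal D$ do not change, and those on the members of $\mathcal E$ change by $O(\sqrt{r\ln q})$ per round. At the end we round the remaining free elements arbitrarily, which adds at most $200q^{1/4}$ to every error.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{onesided}]
\emph{Construction.} Let $\eps=h^{-3}$, define $D,\eta$ by~\eqref{Deta}, and take $T$ and $Y$ from Lemma~\ref{binary}. Put $\Theta=(NT|Y|/\eta)^D$, and let $q$ be the least prime exceeding $\Theta^{20}$. Then $q=N^{O(\ln h)}$. The numbers $h$, $3^D$ and $\ln q$ are bounded by fixed powers of $\ln N$, which we use below without comment.

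As queries we take all $D$-tuples of clauses no two of which share a variable. A clause shares a variable with at most $13$ clauses, so $|Q|\ge M^D/2$. Definition~\ref{system}(i) holds because $(1-\gamma/6)^D<\eps/8$. There are at most $\Theta$ types.

The sites are the points of $\F_q^2$. The type of a point depends only on its first coordinate, and the $q$ values of this coordinate are divided among the types as evenly as possible. This defines a column system with $J\ge q^2/\Theta$. Let $\mathcal C$ be the set of its columns.

A \emph{test} is a pair $(u,t)\in[N]^D\times[T]$, where $u$ is regarded as a tuple of variables. Divide the $q^2$ non-vertical lines among the tests as evenly as possible. Let $R$ consist of the triples $\rho=(L,\sigma,\chi)$, where $L$ is a line, $\sigma\in\{1,2\}$, and $\chi$ is an assignment to the variables in the test $(u,t)$ of $L$. Let $E_\rho^s$ be the set of columns whose letters $y_1,\dots,y_D$ and answer $\alpha$ satisfy
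\begin{equation}\label{E}
\text{for some $i\in[D]$, the assignment $\chi$ makes $\alpha_i$ false and $y_i(s,t)=1$.}
\end{equation}
A literal whose variable does not occur in $u$ is not made false. For vertical $L$, the assignment $\chi$ and the sets $E^s_\rho$ are empty. Finally, put
\[
F_\rho^s=\begin{cases}E_\rho^s\cup L&\text{if }s=\sigma,\\ E_\rho^s&\text{otherwise.}\end{cases}
\]

\medskip
\emph{Proof of (i).} Fix a satisfying assignment, and let $S$ contain, at each site, one column whose answer consists of true literals. For any signing $x$ of $S$, identity~\eqref{lines} gives a line with $x(L)^2\ge q^3/(q^2+q)\ge q/2$. Let $\chi$ agree with the satisfying assignment, so that $E^1_\rho$ and $E^2_\rho$ are disjoint from $S$. Take $\sigma=1$ if $x(L)>0$, and $\sigma=2$ otherwise. Then $x(F^1_\rho)-x(F^2_\rho)=|x(L)|$.

\medskip
\emph{Proof of (ii).} We will apply Lemma~\ref{plane}, with $\mathcal D$ formed by the sets $E_\rho^s\cap S$, and $\mathcal E$ formed by the sets $E^s_\rho\cap L\cap S$, where $L$ is the line of $\rho$. The set $E^s_\rho$ depends only on $s,u,t$ and $\chi$. So $|\mathcal D|\le\Theta^2\le q^{1/4}$, and clearly $|\mathcal E|,|S|\le q^3$.

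The proportion of queries containing a given variable is at most $10D/M=6D/N$. A non-vertical line has exactly one point with each first coordinate. Hence the members of $\mathcal E$ have size at most $r=12D^23^Dq/N$. Consequently, both $\sqrt r\ln^2q$ and $q^{1/3}$ are at most $\sqrt q/h$.

Our starting point $x_0\in\R^S$ will satisfy
\begin{equation}\label{tiny}
\|x_0\|_\infty\le3^{-D}q^{-1},
\end{equation}
so that $|x_0(A)|\le1$ for every subset $A$ of a line. By Lemma~\ref{plane}(iii) and (iv), the resulting signing then satisfies
\begin{equation}\label{total}
x(F_\rho^s)=x_0(E_\rho^s)+\mathbf 1_{\{s=\sigma\}}\,e(L)+O(\sqrt q/h).
\end{equation}
If $S$ is not dense, take $x_0=0$ and $\mathcal B=\emptyset$. Then $\beta_1\le h^{-3}$, so $e(L)=O(\sqrt q/h)$ for every line, and we are done.

Now let $S$ be dense, and let $X$ be the set of conflicted variables. For each literal $\ell$ of a variable in $X$, apply Lemma~\ref{binary} to $Y_\ell$ and $\theta_1,\theta_2$, obtaining $\mu_{\ell,y}$ and $z_\ell(s,t)$. Put
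\[
\zeta_\ell=\sum_{y\in Y_\ell}\mu_{\ell,y}\,\pi_{\ell,y}\qquad\text{and}\qquad x_0=2C_0\sqrt q\,\sum_\ell\zeta_\ell .
\]
By~\eqref{pi}, $\|x_0\|_\infty=O\big(\sqrt q\,NT/(\eps\eta J)\big)=O(\Theta^3q^{-3/2})$, which implies~\eqref{tiny}.

The labels of the columns in the support of $\zeta_\ell$ differ only in the letter at the position of $\ell$. If $\chi$ does not make $\ell$ false, or if~\eqref{E} holds at another position, then membership in $E^s_\rho$ does not depend on this letter, and $\zeta_\ell(E^s_\rho)=0$. In the remaining case, $\theta_s\zeta_\ell(E^s_\rho)=z_\ell(s,t)\in[0,1]$. As $\chi$ makes at most $D$ literals false,
\begin{equation}\label{push}
0\le\theta_s\,x_0(E_\rho^s)\le2C_0D\sqrt q\qquad\text{for all $\rho$ and $s$.}
\end{equation}
Together with~\eqref{total} and Lemma~\ref{plane}(i), this gives the upper bound in (ii).

Call a test $(u,t)$ \emph{good} if $u$ contains a variable of $X$, and for the first such variable $v$, both literals $\ell$ of $v$ have the following properties:
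\begin{itemize}
\item[(a)] apart from $v$, no variable of the answer fixed for $\ell$ occurs in $u$;
\item[(b)] $z_\ell(1,t)\ge1/2$ and $z_\ell(2,t)\ge1/2$.
\end{itemize}
Choose a test uniformly at random. By Lemma~\ref{conflict}, $u$ misses $X$ with probability at most $(1-\gamma/6)^D\le\eps$. By a union bound over pairs of positions of $u$, (a) fails with probability at most $2D^3/N\le\eps$. Since $t$ is independent of $u$, (b) fails with probability at most $2\eps$. Let $\mathcal B$ consist of the vertical lines and the lines whose test is not good. Then $|\mathcal B|\le q+8\eps q^2\le9\eps q^2$.

If $L\in\mathcal B$, then $e(L)=O(\sqrt q/h)$ by Lemma~\ref{plane}(ii), and the lower bound in (ii) follows from~\eqref{total} and~\eqref{push}.

If $L\notin\mathcal B$, then $\chi$ makes one literal $\ell$ of $v$ false. The clauses of a query share no variable, so by (a), $\chi$ makes no other entry of the answer fixed for $\ell$ false. By (b), we obtain $\theta_sx_0(E^s_\rho)\ge C_0\sqrt q$. On the other hand, $|e(L)|\le C_0\sqrt q+O(\sqrt q/h)$ by Lemma~\ref{plane}(i). So the lower bound follows from~\eqref{total} in this case as well.
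\end{proof}

\end{document}
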